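\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\II}{\mathcal I}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Non-uniqueness below $L^2$]{Amplification, resonant collisions, and non-uniqueness below $L^2$ for non-integrable Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Christ, Colliander and Tao showed that the flow of the defocusing cubic nonlinear Schr\"odinger equation on the line is not uniformly continuous in $H^s$ for $s<0$. Harrop-Griffiths, Killip and Vi\c san later used complete integrability to show that it is nevertheless continuous for $s>-1/2$.

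We prove that the cubic equation is the only mass-subcritical power equation on the line which is well-posed below $L^2$. For every other power, either sign, and every $s<0$, there is a dense set of data in $H^s$ each of which has a continuum of distributional solutions. All these solutions are strong limits of solutions with Schwartz data. The proof uses an infinite chain of unstable wave packets, which carries a vanishing perturbation from infinite frequency down to finite frequency.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{nls}
iu_t+u_{xx}=F(u):=\mu|u|^{p-1}u,\qquad u(0)=u_0\in H^s(\R),
\end{equation}
for the mass-subcritical powers $1<p<5$. The equation is defocusing if $\mu=1$ and focusing if $\mu=-1$. We ask for which $s$ solutions depend continuously on their data.

\subsection{The Galilean threshold}

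The basic positive result is the following.

\begin{theorem}\cite{tsu}
The problem \eqref{nls} is globally well-posed in $L^2$, with locally Lipschitz dependence on the data.
\end{theorem}

Write $S(t)$ for the resulting flow. Scaling suggests that well-posedness might persist down to $s_c=\frac12-\frac2{p-1}<0$, while Galilean invariance suggests that it stops at $s=0$. For $p=3$, uniform continuity fails for every $s<0$. This is due to Kenig, Ponce and Vega \cite{kpv} in the focusing case and to Christ, Colliander and Tao \cite{cct1} in the defocusing case. It was extended to all $p\ge2$ in \cite{cct2}.

Failure of uniform continuity leaves open whether the problem is well-posed in the sense of Hadamard. For the cubic equation it is. After the a priori bounds of \cite{cct3,kt1,kvz,kt2}, Harrop-Griffiths, Killip and Vi\c san proved:

\begin{theorem}\label{hkv}\cite{hkv}
If $p=3$ and $s>-1/2$, the solution map extends from the Schwartz class to a continuous map $\R\times H^s\to H^s$.
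\end{theorem}

Their proof uses complete integrability, and they suggest that the phenomenon is special to integrable equations. On the other hand, a priori bounds below $L^2$ hold for many non-integrable cubic flows \cite{imt}. Discontinuity has been proved by way of norm inflation, which in negative Sobolev spaces is known for $s\le-1/2$ under smoothness restrictions \cite{cct2}, and for polynomial nonlinearities \cite{cds,kis,oh}. The only polynomial among our nonlinearities is the cubic one. To our knowledge, continuity for slightly negative $s$ has not been decided for any other $p\in(1,5)$.

\subsection{Non-uniqueness}

We show that it fails for all of them.

\begin{theorem}\label{main}
Let $1<p<5$, $p\ne3$, $\mu=\pm1$ and $s<0$. There is a dense set of $u_0\in H^s(\R)$ with the following property. There are Schwartz functions $f^0_n,f^1_n$ with
\[
f_n^0\to u_0,\quad f^1_n\to u_0\quad\text{in }H^s,\qquad \|f^0_n-f^1_n\|_{L^2}\to0,
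\]
whose solutions converge in
\begin{equation}\label{space}
C([0,1];H^s)\cap L^p_{\rm loc}([0,1]\times\R)
\end{equation}
to distributional solutions $u^0,u^1$ of \eqref{nls} with datum $u_0$. These differ on $(0,T)\times\R$ for every $T>0$. Moreover, $u_0$ is the datum of a continuum of distinct solutions which are limits in \eqref{space} of solutions with Schwartz data.
\end{theorem}

Thus the solution map has no continuous extension to any open subset of $H^s$, however short the time interval, and even as a map into distributions. Together with Theorem \ref{hkv} this gives a classification.

\begin{corollary}
Let $1<p<5$ and $\mu=\pm1$. The solution map of \eqref{nls} extends continuously to $H^s$ for some $s<0$ if and only if $p=3$.
\end{corollary}

Non-unique generalized solutions of the periodic cubic equation were constructed by Christ \cite{christ}; see also \cite{peng}. There the nonlinearity has to be interpreted in an extended sense. In Theorem \ref{main} it is a locally integrable function, the solutions are limits of exact solutions, and $s$ may be scaling-subcritical.

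\subsection{The method}

For $s<0$, a wave packet at frequency $N$ can have mass $N^{\eps}$ and still be small in $H^s$. This is enough mass for an instability which amplifies errors by a factor $N^2$ in a time $o(1)$. We call such a packet an \emph{amplifier}; amplifiers are constructed in Section \ref{amp}.

When the packet crosses a slower amplifier, it perturbs the latter by about $N^{-1}$. If $p\ne3$, a resonance with two auxiliary packets makes this perturbation depend on the state of the fast packet and point in an unstable direction of the slow one (Section \ref{coll}). A chain of amplifiers at frequencies $N_k\to\infty$ can therefore pass a signal from $k=\infty$ down to $k=1$ in an arbitrarily short time (Section \ref{proof}).

We have no control of an amplifier after it has been used, beyond the conservation laws. Section \ref{dec} shows that these suffice to keep all unwanted interactions of size $N^{-1-c}$, below the size of the signal.

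The idea of a cascade of errors from infinite frequency goes back to Lorenz \cite{lorenz}. Non-uniqueness has been derived from inverse cascades in \cite{christ,cp} and from instability in \cite{abc}. Our amplifiers use the Benjamin--Feir instability \cite{bf} if $\mu=-1$, and a parametric instability like that of \cite{slv} if $\mu=1$. Their construction combines the small dispersion regime of \cite{cct1,cct2} with high order approximate solutions, as in Grenier \cite{gre}. Resonant transfer from high to low frequency was used for norm inflation in \cite{cds}.

\section{Notation and basic estimates}

Fix $p,\mu,s$ and put $\nu=\min(1,p-1)$. The letters $C,c$ denote large and small positive constants depending only on $p$. We choose parameters
\[
0<\eps\ll\delta\ll\sigma\ll1,
\]
each small depending on $p,s$ and those to its right. Finally we choose $N_1$ large, and set $N_{k+1}=N_k^{1+2\sigma}$. When a large parameter $N$ is understood, $M$ stands for $N^{C\eps}$, with $C$ changing from line to line. Thus $M$ absorbs logarithms and constants.

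We write $\|\cdot\|$ for the $L^2(\R)$ norm or operator norm, and $\la f,g\ra=\Re\int f\bar g$. Put $\|f\|_\Sigma=\|f\|+\|f_x\|+\|xf\|$, so that $|f|\lesssim\la x\ra^{-1/2}\|f\|_\Sigma$. Fix an even smooth $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

Let $\LL=i\partial_t+\partial_x^2$, and let $\DD G$ solve $\LL w=G$, $w(0)=0$. The operators $J\in\{\partial_x,\ ix-2t\partial_x\}$ commute with $\LL$. They satisfy $JF(u)=F'(u)Ju$, where
\[
F'(a)w=\mu\tfrac{p+1}2|a|^{p-1}w+\mu\tfrac{p-1}2|a|^{p-3}a^2\bar w.
\]
On subintervals of $[0,1]$ starting at $0$ we use the norms
\[
Y=L^1_tL^2_x,\qquad \|w\|_X=\|w(0)\|+\|\LL w\|_Y,\qquad \|w\|_{X^1}=\|w\|_X+\sum_J\|Jw\|_X .
\]
The last one controls $L^\infty_t\Sigma$. A \emph{frame} is a Galilean symmetry
\[
\Gamma w=e^{i(\varphi+\xi x-\xi^2t)}w(t,x-y-2\xi t),
\]
with frequency $\xi$ and center $y+2\xi t$. We have $J\Gamma w=\Gamma Jw+O(|\xi|+|y|)\Gamma w$.

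We use the Strichartz estimate $\|w\|_{L^\infty_tL^2_x}+\|w\|_{L^4_tL^\infty_x}\lesssim\|w\|_X$, and the $L^2$ stability of solutions of bounded mass which follows from it \cite{caz}. We also use local smoothing \cite{kpv0}: if the spatial Fourier transform of $w$ vanishes within distance $R$ of $\xi$, then
\begin{equation}\label{ls}
\|1_{|x-y-2\xi t|\le\ell}\,w\|_{L^2_{t,x}}\lesssim(\ell/R)^{1/2}\|w\|_X .
\end{equation}
Since $p<5$, the identities for mass, energy and $\|xv\|^2$, with the Gagliardo--Nirenberg inequality, give
\begin{equation}\label{cons}
\|v\|_{X^1}\le C(1+\|v(0)\|_\Sigma)^C\quad\text{if}\quad\|\LL v-F(v)\|_{L^1\Sigma}\le1 .
\end{equation}

Interactions are measured by $\II(a,b)=\min(|a|,|b|)\max(|a|,|b|)^{p-1}$. Separating the cases $|b|\le|a|/2$ and $|b|>|a|/2$, one finds
\begin{gather}
|F(a+b)-F(a)-F(b)|+|a|\,|F'(a+b)-F'(a)|\lesssim\II(a,b),\label{I1}\\
\II(a,b)\le|a|^{p-1}|b|+|b|^p,\qquad \II\Big(a,\sum_{j\le n}b_j\Big)\le n^p\sum_{j\le n}\II(a,b_j).\label{I2}
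\end{gather}

\begin{lemma}\label{cross}
Suppose that $|a|,|b|\le M$ and $\|\la x-x_a(t)\ra a\|+\|\la x-x_b(t)\ra b\|\le M$, where $x_a-x_b$ is affine with slope of size $\sim N$. Then $\|\II(a,b)\|_Y\le M/N$ on time intervals of length at most $1$.
\end{lemma}

\begin{proof}
We have $\II(a,b)\le M\min(|a|,|b|)$, so $\|\II(a,b)\|\le M\la x_a-x_b\ra^{-1}$. Integrate in time.
\end{proof}

\section{Amplifiers}\label{amp}

Constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $\eps$ in this section.

\begin{proposition}\label{ampl}
There is $\gamma_0=\gamma_0(\eps)>0$ such that the following holds for large $N$. Put $\gamma=\gamma_0N^{2\eps}$ and $T=2\gamma^{-1}\log N$. There is a smooth nowhere vanishing $U$ on $[0,T]\times\R$ with
\begin{equation}\label{U}
\begin{gathered}
|U|\le Me^{-|x|/M},\qquad |U|^{p-1}\lesssim\gamma,\qquad |U_t|+|U_x|\le M|U|,\\
\|\LL U-F(U)\|_{L^1\Sigma}\le N^{-10}.
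\end{gathered}
\end{equation}
The real-linear propagator $\Lambda$ of $\LL w=F'(U)w$ satisfies
\begin{equation}\label{upper}
\|\Lambda(t,t')\|\le Me^{\gamma(t-t')}\qquad(0\le t'\le t\le T),
\end{equation}
and there is $\phi$ with
\begin{equation}\label{lower}
\|\phi\|_\Sigma\le M,\qquad\|\Lambda(t,0)\phi\|\ge e^{\gamma t}\qquad(0\le t\le T).
\end{equation}
\end{proposition}

It is essential that the exponents in \eqref{upper} and \eqref{lower} agree, so that noise is amplified no faster than the signal. By \eqref{U} and Gronwall's inequality, we also have $\|\Lambda(t,t')\|\le M$ in both time directions when $|t-t'|\le2/\gamma$.

Put $V=N^\eps$. By the scaling $U\mapsto V^{2/(p-1)}U(V^2t,Vx)$, it suffices to prove the proposition with $\gamma=\gamma_0$, $T=2\gamma_0^{-1}\log N$, and $N^{-11}$ in place of $N^{-10}$.

\subsection{A parametric resonance}

Let $q=(p+1)/2$. For $|b|<|a|$ set
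\[
\HH(|a|^2,|b|^2)=\frac\mu{2\pi q}\int_0^{2\pi}|a+be^{i\Theta}|^{2q}d\Theta=\frac\mu q\sum_{j\ge0}\binom qj^2|a|^{2q-2j}|b|^{2j}.
\]
Subscripts $0,1$ denote derivatives in the two arguments of $\HH$. The Fourier coefficients of $F(a+be^{i\Theta})$ of orders $0$ and $1$ are $\HH_0a$ and $\HH_1b$. For $\mu=1$ the function
\[
\kappa(A,B):=B^2\HH_{11}(A^2,B^2)=\tfrac2q\tbinom q2^2A^{p-3}B^2\big(1+O(B^2/A^2)\big)
\]
is increasing in $B$.

Let $\mu=1$ and $\eta=\eps/100$. For $z=|z|e^{i\varphi}$, the equation
\begin{equation}\label{hill}
i\dot z=z+h(t)(z+\bar z)
\end{equation}
reads $(\log|z|)^{\boldsymbol\cdot}=-h\sin2\varphi$, $\dot\varphi=-1-h(1+\cos2\varphi)$. Choose a positive smooth $\pi$-periodic $H$ with
\[
-\int_0^\pi H(\varphi)\sin2\varphi\,d\varphi\ge(1-\eta/2)\int_0^\pi H(\varphi)\,d\varphi .
\]
Solve these equations with $h=\beta H(\varphi)$, where $\beta>0$ is small. Then $h$ is a periodic function of $t$, with some mean $\bar h$. Since $\dot\varphi=-1+O(\beta)$,
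\[
|z(t)|\sim e^{\gamma_1t},\qquad(1-\eta)\bar h\le\gamma_1\le\bar h .
\]
We set $\gamma_0=(1+\eta)\bar h$. Define $B_0>0$ by $\frac2q\binom q2^2B_0^2=\beta$. Since $p\ne3$, for small $\beta$ the implicit function theorem gives a smooth periodic $A_*\ge2B_0$ with
\[
\kappa(A_*(2t),B_0)=h(t).
\]
Let $0\le B\le B_0$ be smooth, supported in $[-\eps_0,\eps_0]$, and equal to $B_0$ on $[-\eps_0/2,\eps_0/2]$. The constant $\eps_0\in(0,1)$ is chosen below.

If $\mu=-1$ we simply take $A_*=1$, $B=0$, and $\gamma_0=\gamma_1=(p-1)/2$.

\subsection{The approximate solution}

We seek $U=\UU(t,y,\Theta)$ with $y=x/V$ and $\Theta=Vx-V^2t$. The equation becomes
\[
V^2(\partial_\Theta^2-i\partial_\Theta)\UU+(i\partial_t+2\partial_\Theta\partial_y)\UU+V^{-2}\partial_y^2\UU=F(\UU).
\]
The first operator multiplies $e^{il\Theta}$ by $V^2(l-l^2)$.

Let $0<m\le1$ be smooth, equal to $1$ on $[-3,3]$ and to $e^{-|y|}$ for large $|y|$. Put $A(y)=A_*(y)m(y/T)$, and
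\[
\UU_0=a+be^{i\Theta},\qquad a=A(y)e^{i\vartheta_0},\qquad b=B(y-2t)e^{i\vartheta_1}.
\]
The phases vanish at $t=0$ and solve $\partial_t\vartheta_0=-\HH_0$, $(\partial_t+2\partial_y)\vartheta_1=-\HH_1$. The second phase is needed only in the tube $\mathcal T=\{|y-2t|\le\eps_0\}$, on which $m(y/T)=1$. Note that $|\UU_0|\sim m(y/T)$.

Call a smooth function of $(t,y,\Theta)$ \emph{admissible} if it is independent of $\Theta$ outside $\mathcal T$, and each of its derivatives is $O(T^jm(y/T))$ for some $j$. Since $|\UU_0|\sim m(y/T)$, applying any derivative $F^{(n)}(\UU_0)$ to $n$ admissible functions gives an admissible function.

Insert $\UU=\sum_{j\le n}V^{-2j}\UU_j$. At order $V^0$, the modes $l=0,1$ are satisfied by our choice of phases, and the other modes determine the modes $l\ne0,1$ of $\UU_1$. At order $V^{-2j}$, $j\ge1$, we must solve
\[
(\partial_\Theta^2-i\partial_\Theta)\UU_{j+1}+(i\partial_t+2\partial_\Theta\partial_y)\UU_j-F'(\UU_0)\UU_j=G_j,
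\]
where $G_j$ is admissible and already known, as are the modes $l\ne0,1$ of $\UU_j$. Write the remaining modes of $\UU_j$ as $e^{i\vartheta_0}a_j$ and $e^{i\vartheta_1}b_j$. Projecting onto $l=0,1$ gives
\begin{align*}
i\partial_ta_j&=c_{00}\Re a_j+c_{01}\Re b_j+\text{known terms},\\
i(\partial_t+2\partial_y)b_j&=c_{10}\Re a_j+c_{11}\Re b_j+\text{known terms},
\end{align*}
with real coefficients. We integrate from zero data, finding first the real parts and then the imaginary parts. This costs only powers of $T$, and $b_j$ is supported in $\mathcal T$. The other modes of the equation determine those of $\UU_{j+1}$.

Hence all $\UU_j$ are admissible. The residual is $V^{-2n}$ times an admissible function, and $T\sim\log N$. Taking $n$ large depending on $\eps$, we obtain \eqref{U}. We also have $F'(U)=F'(\UU_0)+O(V^{-1})$ uniformly.

\subsection{The upper bound}

If $\mu=-1$, then $\frac d{dt}\|w\|\le\frac{p-1}2\|U\|_\infty^{p-1}\|w\|$ and $|U|\le1+V^{-1}$. This gives \eqref{upper}.

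Let $\mu=1$. Here $o(1)$ refers to $V\to\infty$, and $C_*$ denotes constants independent of $\eps_0$, $V$ and of the parameter $\lambda\in(0,1)$ below. Write
\[
F'(\UU_0)w=F'(a)w+B_1w+B_2\bar w .
\]
The $B_j$ are bounded by $C_*$ and supported in $\mathcal T$, and $B_1$ is real. Put $g=\frac{p-1}2A^{p-1}$ and $e^{-i\vartheta_0}w=f_1+if_2$, with $f_1,f_2$ real. The $x$-derivatives of $\vartheta_0$ and $\sqrt g$ are $o(1)$. Thus
\begin{align*}
\tfrac d{dt}\|w\|^2&=-4\la gf_1,f_2\ra+2\Im\textstyle\int B_2\bar w^2+o(1)\|w\|^2,\\
\partial_tf_1&=-\partial_x^2f_2+O(1_{\mathcal T}|w|)+e,\qquad\|e\|_{H^{-1}}=o(1)\|w\|.
\end{align*}
Let $K=(\lambda^2-\partial_x^2)^{-1}$, and consider the equivalent norm
\[
\mathcal N=\|w\|^2+2\la K\sqrt gf_1,\sqrt gf_1\ra .
\]
Since $-\partial_x^2K=1-\lambda^2K$, the terms $\la gf_1,f_2\ra$ cancel in $\mathcal N'$. They leave
\[
-4\lambda^2\la K\sqrt gf_1,\sqrt gf_2\ra\le C_*\lambda\mathcal N,
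\]
because $\|K^{1/2}\|\le1/\lambda$. Consequently
\[
\mathcal N'\le(C_*\lambda+o(1))\mathcal N+2\Big|\int B_2\bar w^2\Big|+C_*\|w\|\,\|1_{\mathcal T}K\sqrt gf_1\|.
\]

Split $w=w_1+w_2$, where $w_1$ has the frequencies $|\xi-V|\le V/10$. Let $\mathcal T'=\{|y-2t|\le2\eps_0\}$. The operator $K$ has order $-2$ and an exponentially decaying kernel, so
\[
\|1_{\mathcal T}K\sqrt gf_1\|\le C_*\lambda^{-2}\|1_{\mathcal T'}w_2\|+o(1)\|w\|.
\]
Expand $B_2$ in a Fourier series in $\Theta$. The spectrum of $\bar w_1^2$ lies within $V/5$ of $-2V$. Integrating by parts, all modes except $e^{2i\Theta}$ together contribute $o(1)\|w\|^2$ to $\int B_2\bar w_1^2$. The coefficient of $e^{2i\Theta}$ is $\partial_{\bar b}(\HH_1b)=b^2\HH_{11}$. On $\mathcal T$ its modulus is
\[
\kappa(A,B)\le h(y/2)\le h(t)+C_*\eps_0 .
\]
Therefore
\[
\mathcal N'\le\big(2h(t)+C_*(\lambda+\eps_0)+o(1)\big)\mathcal N+C_*\lambda^{-2}\|w\|\,\|1_{\mathcal T'}w_2\|.
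\]
On any interval $[t_0,t_0+1]$, Gronwall's inequality and \eqref{ls} give
\[
\|1_{\mathcal T'}w_2\|_{L^2_{t,x}}\le C_*\eps_0^{1/2}\|w(t_0)\|.
\]
Choose $\lambda$ small, then $\eps_0$ small, then $V$ large. On each such interval $\mathcal N$ then grows by a factor of at most $\exp(2\int h+2\eta\bar h)$. Hence $\|\Lambda(t,t')\|\lesssim e^{\gamma_0(t-t')}$.

\subsection{The lower bound}

If $\mu=-1$, take $w^*=e^{it+i\pi/4+\gamma_0t}\chi(y)\cos(\sqrt{\gamma_0}\,x)$. This solves $\LL w=F'(a)w$ up to terms in which a derivative falls on $\chi(y)$.

If $\mu=1$, start from
\[
e^{i\Theta+i\vartheta_1}\,\chi\big(4(y-2t)/\eps_0\big)\,z(y/2)\cos(x-2Vt).
\]
On its support $\kappa(A,B)=h(y/2)$. By \eqref{hill}, the mode $e^{i\Theta}$ of the equation $\LL w=F'(\UU_0)w$ holds with relative error $O(T^C/V)$. The other modes are smooth functions of $(t,y)$, rapidly decaying in $l$, times $e^{il\Theta\pm i(x-2Vt)}$ with $l\ne1$. The operator $\LL$ multiplies such an exponential by
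\[
(l-l^2)V^2\pm2(1-l)V-1,
\]
which has size $\gtrsim V$. Dividing by this number gives a corrector of relative size $O(T^C/V)$ which removes these modes up to the same relative error. Let $w^*$ be the corrected function.

In both cases
\[
\|w^*(t)\|\sim V^{1/2}e^{\gamma_1t},\qquad\|\LL w^*-F'(U)w^*\|\lesssim T^CV^{-1/2}e^{\gamma_1t}.
\]
Put $\phi=w^*(0)$. The upper bound gives $\|\Lambda(t,0)\phi-w^*(t)\|\lesssim T^CV^{-1/2}e^{\gamma_0t}$. Since $e^{(\gamma_0-\gamma_1)T}\le N^{4\eta}\ll V^{1/2}$, we obtain \eqref{lower}. This proves Proposition \ref{ampl}.

\subsection{Perturbations of an amplifier}

The next lemma shows that the $\Sigma$ norm of a perturbation grows no faster than its $L^2$ norm.

\begin{lemma}\label{reg}
If $\LL w=F'(U)w+e$ on a subinterval of $[0,T]$ containing $t_0$, then
\begin{equation}\label{reg1}
\|w\|_{L^\infty\Sigma}\le M\big(\|w\|_{L^\infty L^2}+\|w(t_0)\|_\Sigma+\|e\|_{L^1\Sigma}\big).
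\end{equation}
If $\|w\|_\Sigma\le1$, then $\mathcal R(w)=F(U+w)-F(U)-F'(U)w$ satisfies
\begin{equation}\label{reg2}
\|\mathcal R(w)\|\le M\|w\|_\Sigma^\nu\|w\|,\qquad\|\mathcal R(w)\|_\Sigma\le M\|w\|_\Sigma^{1+\nu}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{U} we have $|\partial_tF'(U)|\lesssim|U|^{p-2}|U_t|\le M$. Hence
\[
\Big|\frac d{dt}\big(\|w_x\|^2+\la F'(U)w,w\ra\big)\Big|\le M\|w\|^2+M\|w\|_{H^1}\|e\|_{H^1}.
\]
Also $|\frac d{dt}\|xw\||\lesssim\|w_x\|+M\|w\|+\|xe\|$, since $|x||U|^{p-1}\le M$. These give \eqref{reg1}.

H\"older continuity of $F'$ gives $|\mathcal R(w)|\le M|w|^{1+\nu}$. Further,
\[
\partial_x\mathcal R=[F'(U+w)-F'(U)]w_x+[F'(U+w)-F'(U)-F''(U)w]U_x .
\]
The first term is at most $M|w|^\nu|w_x|$. For the second use $|U_x|\le M|U|$. It is at most $M|U|^{p-2}|w|^2$ if $|w|\le|U|/2$, and at most $M|w|^p$ otherwise. Both are bounded by $M|w|^{1+\nu}$.
\end{proof}

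\section{Decoupling of fast wave packets}\label{dec}

Consider finitely many packets, indexed by $\alpha$. Each has a \emph{level} $k(\alpha)\ge1$, and there are at most three on each level. Put $N_\alpha=N_{k(\alpha)}$, $N_{\alpha\beta}=\max(N_\alpha,N_\beta)$ and $M_\alpha=N_\alpha^{C\eps}$. Each packet has a profile $g_\alpha$, and a frame $\Gamma_\alpha$ with frequency $\xi_\alpha$ and center $x_\alpha(t)$. We assume
\begin{equation}\label{hyp}
\begin{gathered}
N_\alpha\le\xi_\alpha\le5N_\alpha,\qquad|x_\alpha(0)|\le N_\alpha,\qquad|\xi_\alpha-\xi_\beta|\ge\tfrac12N_{\alpha\beta}\quad(\alpha\ne\beta),\\
\|g_\alpha\|_\Sigma\le M_\alpha,\qquad g_\alpha(x)=0\ \text{ for }|x|>N_\alpha^{1/2}.
\end{gathered}
\end{equation}
Let $u$ solve \eqref{nls} with datum $\sum\Gamma_\alpha(0)g_\alpha$. All estimates are uniform in the number of packets, and $o(1)$ refers to $N_1\to\infty$. There are $O(\log R)$ packets with $N_\alpha\le R$, and $\sum N_\alpha^{-c}=o(1)$.

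\subsection{The decomposition}

With $R_\alpha=N_\alpha^{1/10}$, define
\[
P_\alpha=\chi\Big(\frac{-i\partial_x-\xi_\alpha}{R_\alpha}\Big),\qquad
Q_\alpha(t)=P_\alpha\,\chi\Big(\frac{x-x_\alpha(t)}{100R_\alpha}\Big)P_\alpha,\qquad Q=\sum Q_\alpha .
\]
The $Q_\alpha$ act on disjoint frequency intervals. Hence $\|Q\|\le1$ and $\|[J,Q]\|\lesssim1$. The rapid decay of the kernel of $P_\alpha$ gives
\begin{equation}\label{local}
\|Q_\alpha f\|\le\|1_{|x-x_\alpha|\le N_\alpha^{1/8}}f\|+N_\alpha^{-10}\|f\|.
\end{equation}
Define $v_\alpha$ by the system
\begin{equation}\label{system}
\LL v_\alpha=F(v_\alpha)+Q_\alpha E,\quad v_\alpha(0)=\Gamma_\alpha(0)g_\alpha,\quad E=F(u)-\sum F(v_\beta).
\end{equation}
By the usual contraction argument in the $L^2$ metric, it can be solved in $\Sigma$ as long as the $\Sigma$ norms stay bounded. The remainder is
\[
r=u-\sum v_\alpha=\DD(1-Q)E .
\]
We also put
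\[
E^{k}=F\Big(r+\sum_{k(\alpha)\le k}v_\alpha\Big)-\sum_{k(\alpha)\le k}F(v_\alpha).
\]
Given $\alpha$, $N$ and a line $x_*(t)$, write $d(t)=|x_\alpha(t)-x_*(t)|$ and
\[
\Omega=\{(t,x):d(t)\ge N^{1/6},\ |x-x_\alpha(t)|\le d(t)/2\}.
\]

\begin{proposition}\label{decouple}
The $v_\alpha$ exist on $[0,1]$, and the following hold.

{\rm(i)} $\|E\|_Y\le N_1^{-1+\delta}$. For each $R\ge N_1$ we can write $E=E_1+E_2$ with $\|E_1\|_{L^1\Sigma}+R\|E_2\|_Y\le R^\delta$.

{\rm(ii)} $\|\Gamma_\alpha^{-1}v_\alpha\|_{X^1}\le M_\alpha$, \ $\|Q_\alpha E\|_Y\lesssim N_\alpha^{-1+\delta}$, \ $\|\Gamma_\alpha^{-1}Q_\alpha E\|_{L^1\Sigma}\le N_\alpha^{-4/5}$.

{\rm(iii)} $\|r(t)\|_\infty=o(1)$. For $\ell\ge1$, the parts of $r(t)$ with $|x|\ge\ell$ and with $|\xi|\ge\ell$ have $L^2$ norm $O(\ell^{-1+\delta})$.

{\rm(iv)} $\|E-E^k\|_Y\le N_{k+1}^{-1+2\delta/3}$ for $k\ge0$.

{\rm(v)} We have
\[
\big\|1_\Omega(|v_\alpha|^{p-1}|w|+|w|^p)\big\|_Y\le N^{-1-c}
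\]
in two cases. The first is $w=r$, $x_*=0$, $N=N_\alpha$. The second is $w=v_\beta$, $x_*=x_\beta$, $N=N_{\alpha\beta}$, provided that $N\le N_\alpha^2$ and $d(0)\ge N^{3/4}$.
\end{proposition}

\subsection{Two linear estimates}

Put $\omega_\alpha=\la x-x_\alpha(t)\ra^{-\nu/2}$. The first bound in (ii) gives $|v_\alpha|^{p-1}\le M_\alpha\omega_\alpha$.

\begin{lemma}\label{avoid}
If $w=e^{it\partial_x^2}(1-Q_\alpha(0))f+\DD(1-Q_\alpha)G$, then
\[
\|\omega_\alpha w\|_Y\le N_\alpha^{-c}(\|f\|+\|G\|_Y).
\]
The same holds with $Q$ in place of $Q_\alpha$.
\end{lemma}

\begin{proof}
By Minkowski's inequality and Galilean invariance, it suffices to treat one free wave, with $x_\alpha=\xi_\alpha=0$. Write $R=R_\alpha$. On $|x|\ge R^{1/2}$ the weight is at most $R^{-\nu/4}$. On $|x|\le R^{1/2}$ use
\[
1-Q_\alpha=(1-P_\alpha^2)+P_\alpha\big(1-\chi(x/100R)\big)P_\alpha .
\]
The first part contributes $O(R^{-1/4})$ by \eqref{ls}. The second starts in $|x|\ge100R$ with speed at most $4R$, and contributes $O(R^{-10})$ by non-stationary phase. For the last claim, note that $1-Q=(1-Q_\alpha)(1-\sum_{\beta\ne\alpha}Q_\beta)$.
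\end{proof}

\begin{lemma}\label{far}
Let $\Gamma_*$ be a frame with center $x_*$ and frequency $\xi_*$, where $|\xi_*-\xi_\alpha|\sim N$. Suppose $\|\Gamma_*^{-1}w\|_{X^1}\le1$. Then $\|1_\Omega|w|^p\|_Y\le N^{-1-c}$. If the frequencies of $w$ are at distance $\gtrsim N$ from $\xi_\alpha$, then also $\|1_\Omega\omega_\alpha w\|_Y\le N^{-1-c}$.
\end{lemma}

\begin{proof}
On $\Omega$ we have $|x-x_*|\ge d/2$. So $|w|\lesssim N^{-1/12}$ there, and
\[
\|1_\Omega w\|_Y\lesssim\int_{d\ge N^{1/6}}\frac{dt}{d(t)}\lesssim\frac{\log N}N .
\]
This proves the first claim. It also proves the second where $|x-x_\alpha|\ge N^{1/12}$.

The function $(x-x_*)w$ is a combination, with bounded time-dependent coefficients, of the functions $\Gamma_*J\Gamma_*^{-1}w$. These are bounded in $X$ and have the same frequency support as $w$. By \eqref{ls} and Cauchy--Schwarz, the region $|x-x_\alpha|\le N^{1/12}$ contributes
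\[
\lesssim\|1_{d\ge N^{1/6}}d^{-1}\|_{L^2_t}\,(N^{1/12}/N)^{1/2}\lesssim N^{-1-1/24}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{decouple}}

Assume that (i) holds on $[0,t_*]$ with the right sides doubled. We derive (ii)--(v) on this interval, and then recover (i). The best constant in (i) is continuous in $t_*$, since $E\in L^1\Sigma$ for a finite system. So this proves the proposition.

\emph{Proof of {\rm(ii)} and {\rm(iii)}.} Taking $R=N_\alpha$ in (i) gives $\|P_\alpha E\|_Y\lesssim N_\alpha^{-1+\delta}$. Since $\|\Gamma_\alpha^{-1}Q_\alpha E\|_\Sigma\lesssim R_\alpha\|P_\alpha E\|$, we obtain (ii) from \eqref{cons}. For any $R\ge N_1$, put $r_j=\DD(1-Q)E_j$. Then
\begin{equation}\label{r12}
r=r_1+r_2,\qquad\|r_1\|_{X^1}\lesssim R^\delta,\qquad\|r_2\|_X\lesssim R^{-1+\delta}.
\end{equation}
With $\|r\|_X\lesssim N_1^{-1+\delta}$, this gives the tail bounds in (iii). Bernstein's inequality then gives the $L^\infty$ bound.

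\emph{Proof of {\rm(v)}.} For $w=r$ take $R=N$. After moving the frequencies above $N/100$ of $E_1$ into $E_2$ by a smooth cutoff, we may assume that $r_1$ has frequencies at most $N/2$. Apply Lemma \ref{far} to $N^{-\delta}r_1$. Apply Lemma \ref{avoid} and the Strichartz bound $\||r_2|^p\|_Y\lesssim\|r_2\|_X^p$ to $r_2$. Since $\eps\ll\delta\ll c$, this gives (v).

For $w=v_\beta$, let $P$ be a smooth cutoff to frequencies within $N/50$ of $\xi_\beta$, equal to $1$ within $N/100$. Lemma \ref{far} handles $|v_\beta|^p$ and $\omega_\alpha Pv_\beta$. The rest, $w'=(1-P)v_\beta$, has $\|w'\|_X\le M/N$. By Lemma \ref{avoid} and the frequency supports,
\[
\|\omega_\alpha w'\|_Y\le MN^{-1}N_\alpha^{-c}+\|Q_\alpha(0)v_\beta(0)\|+\|Q_\alpha F(v_\beta)\|_Y .
\]
The middle term is $O(N_\alpha^{-9})$, by \eqref{local} and the support of $g_\beta$. For the last term, $\Gamma_\beta^{-1}F(v_\beta)$ has $H^1$ norm at most $M$, so $\|Q_\alpha F(v_\beta)\|\le M/N$ at all times. We use this during the time $O(N^{-1/2})$ when $d\le N^{1/2}$. At other times \eqref{local} gives the bound $Md^{-1-\nu/2}+MN_\alpha^{-10}$. The total is at most $N^{-1-c}$.

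\emph{Proof of {\rm(iv)}.} We claim that
\begin{equation}\label{overlap}
\|\II(v_\alpha,v_\beta)\|_Y\le N_{\alpha\beta}^{-1+C\eps},\qquad\|\II(v_\alpha,r)\|_Y\le N_\alpha^{-1+\delta/2}.
\end{equation}
The first is Lemma \ref{cross}. For the second, let $N=N_\alpha$ and $d=|x_\alpha(t)|$, and consider three regions.
\begin{itemize}
\item Where $|x-x_\alpha|\ge d/2$, use $\II\le M|v_\alpha|$. This contributes $M/N$.
\item Where $|x-x_\alpha|\le d/2$ and $d\le N^{1/6}$, use $\II\le M|r|$ and (iii). This contributes $MN^{-1+\delta/6}$.
\item The remaining region is $\Omega$, which is covered by (v).
\end{itemize}
Now order the packets by level, and add those above level $k$ one at a time. By \eqref{I1}, adding $v_\alpha$ changes the expression by $O(\II(v_\alpha,r+\sum_{\beta<\alpha}v_\beta))$. Then \eqref{I2} and \eqref{overlap} give (iv).

\emph{Recovery of {\rm(i)}.} Since $E^0=F(r)$ and $\|r\|_\infty=o(1)$, (iv) gives $\|E\|_Y=o(N_1^{-1+\delta})$.

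Fix $R$ and the decomposition \eqref{r12}. Choose $k$ with $N_k\le R<N_{k+1}$. All sums below are over levels at most $k$. Put
\[
u'=r_1+\sum v_\alpha,\qquad E_1'=F(u')-\sum F(v_\alpha),\qquad E_2'=E-E_1'.
\]
Both $|u'|^{p-1}$ and $|u'+r_2|^{p-1}$ are bounded by a constant times
\[
W=|r|^{p-1}+|r_2|^{p-1}+\sum M_\alpha\omega_\alpha .
\]
Lemma \ref{avoid} and the Strichartz estimate give
\begin{equation}\label{W}
\|W\DD(1-Q)G\|_Y=o(1)\|G\|_Y,\qquad\|W\|_{L^1_tL^\infty_x}\le R^{C\eps}.
\end{equation}
Hence $\|E_2'\|_Y\lesssim\|E-E^k\|_Y+\|Wr_2\|_Y=o(R^{-1+\delta})$. In particular $\|E_1'\|_Y\le1$.

Next,
\[
JE_1'=F'(u')Jr_1+\sum[F'(u')-F'(v_\alpha)]Jv_\alpha .
\]
Here $Jr_1=\DD(1-Q)JE_1-\DD[J,Q]E_1$, and $\|E_1\|_Y\le\|E\|_Y+\|E_2\|_Y\le1$. By \eqref{W}, the first term is $o(R^\delta)$ in $Y$.

In the sum, write $Jv_\alpha=\Gamma_\alpha J\Gamma_\alpha^{-1}v_\alpha+O(N_\alpha)v_\alpha$. The first pieces contribute $R^{C\eps}$. By \eqref{I1} and \eqref{I2}, the second pieces contribute at most
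\[
(\log R)^C\sum_\alpha N_\alpha\Big\|\II(v_\alpha,r)+\II(v_\alpha,r_2)+\sum_{\beta\ne\alpha}\II(v_\alpha,v_\beta)\Big\|_Y .
\]
Lemma \ref{avoid} and the Strichartz estimate give
\[
N_\alpha\|\II(v_\alpha,r_2)\|_Y\lesssim N_\alpha^{1-c}R^{-1+\delta}+R^{1-p(1-\delta)}\lesssim1 .
\]
With \eqref{overlap}, the total is at most $R^{\delta/2+C\eps}$. Thus $\|E_1'\|_{L^1\Sigma}=o(R^\delta)$, and (i) follows. \qed

\section{A resonant collision}\label{coll}

We now compute the effect of a fast amplifier on a slow one, in the frame of the latter. Let $N=N_{k+1}$ and $\tau=N^{-5/6}$. In this section $Q$ denotes the operator $Q_\alpha$ of level $k$ with center and frequency $0$. For a profile $f$ put
\[
f^{(j)}(t,x)=e^{i(jNx-j^2N^2t)}f(x-2jNt).
\]
The slow packet has a profile $U$ with $|U|\le Me^{-|x|/M}$. The fast packet has frequency $4N$, profile $v$ and phase $\varphi_4$. We add two \emph{pumps} of frequencies $N$ and $3N$, with profiles satisfying
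\begin{equation}\label{pumps}
\pi_1,\pi_3\in C_0^\infty([-M,M]),\qquad\|\pi_j\|\le1,\qquad\|\pi_j\|_\Sigma\le M .
\end{equation}
With $\mathcal E(a_1,\dots,a_4)=F(\sum a_j)-\sum F(a_j)$, define the \emph{kick}
\[
K(v)=-iQ\int_{-\tau}^\tau\mathcal E\big(U,\pi_1^{(1)},\pi_3^{(3)},e^{i\varphi_4}v^{(4)}\big)\,dt .
\]

\begin{lemma}\label{kick}
If $\|v\|_\Sigma,\|v'\|_\Sigma\le M$, then
\[
\|K(v)\|\le\frac MN,\qquad\|K(v)\|_\Sigma\le N^{-5/6},\qquad\|K(v)-K(v')\|\le\frac MN\|v-v'\|_\Sigma .
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{I1}, \eqref{I2} and Lemma \ref{cross}. The second follows from the first, since $\|Q\|_{L^2\to\Sigma}\lesssim N^{1/10}$. The derivative of $\mathcal E$ in its last argument is at most
\[
M\big(|U|+|\pi_1^{(1)}|+|\pi_3^{(3)}|\big)^\nu\le M\sum_{j=0,1,3}\la x-2jNt\ra^{-1}\le M\frac{\la x-8Nt\ra}{\la Nt\ra}.
\]
Integration in $t$ gives the third bound.
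\end{proof}

The next lemma is false for the cubic equation. It rests on the resonance $0+3+3=1+1+4$, $0^2+3^2+3^2=1^2+1^2+4^2$.

\begin{lemma}\label{couple}
Suppose $\|U'\|_\Sigma\le M$, $0<\|\psi\|=\theta\le1$ and $\|\psi\|_\Sigma\le M\theta$. Let $\Lambda$ be a real-linear operator with $\|\Lambda\|\le MG$, and suppose $\|\Lambda\phi\|\ge G$ for some $\phi$ with $\|\phi\|_\Sigma\le M$. Then there are a phase $\varphi_4$ and pumps obeying \eqref{pumps} such that $\Delta=K(U'+\psi)-K(U')$ satisfies
\[
\|\Lambda\Delta\|\ge\frac{G\theta}{MN}.
\]
\end{lemma}

\begin{proof}
We show that a real linear combination of the possible $\Delta$ is close to a multiple of $\phi$.

Choose $|y_0|\le M$ with $|\psi(y_0)|\ge\theta/M$. Fix $0\le\zeta\in C_0^\infty$ with $\|\zeta\|=1$. Let $\lambda=N^{-C_0\eps}$, with $C_0$ to be chosen. For $|x_0|\le1/\lambda$, put $t_0=(x_0-y_0)/8N$ and
\[
\pi_j(x)=\lambda^{-1/2}e^{i\varphi_j}\zeta\big((x-x_0+2jNt_0)/\lambda\big),\qquad j=1,3.
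\]
Both pumps are nonzero at $(t,x)$ only if
\begin{equation}\label{meet}
|x-x_0|+N|t-t_0|\lesssim\lambda .
\end{equation}
This region lies in $|t|<\tau$. On it, $\psi(x-8Nt)=\psi(y_0)+O(M\theta\lambda^{1/2})$.

Write $\Delta=-iQ\int Z\,dt$ and $\Phi=\varphi_4+2\varphi_1-2\varphi_3$. Let $Z_\pm$ be the average of $e^{\mp i\Phi}Z$ over the three phases. Outside \eqref{meet}, $Z$ is independent of $\varphi_1$ or of $\varphi_3$, so $Z_\pm=0$. Inside, with $\Pi=\pi_1^{(1)}+\pi_3^{(3)}$,
\[
Z=F'(\Pi)\big(e^{i\varphi_4}\psi^{(4)}\big)+O\big(M\theta\lambda^{(\nu-p+1)/2}\big).
\]
The conjugate-linear part of $F'(\Pi)$ has degree $2$ under simultaneous rotation of $\varphi_1$ and $\varphi_3$. So it contributes to neither average. The linear part contributes only to $Z_+$. It does so through the Fourier coefficient of order $-2$ of $|\Pi|^{p-1}$ in the variable
\[
\vartheta=\varphi_3-\varphi_1+2Nx-8N^2t .
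\]
The factor $e^{-2i\vartheta}$ exactly cancels the oscillation $e^{i(4Nx-16N^2t)}$ of $\psi^{(4)}$.

Two integrations by parts give
\[
\int_0^{2\pi}f(\cos\vartheta)\cos2\vartheta\,d\vartheta=\frac13\int_0^{2\pi}f''(\cos\vartheta)\sin^4\vartheta\,d\vartheta .
\]
So for $a,b>0$,
\begin{equation}\label{jacobi}
\int_0^{2\pi}|a+be^{i\vartheta}|^{p-1}\cos2\vartheta\,d\vartheta
=\frac{(p-1)(p-3)}3a^2b^2\int_0^{2\pi}|a+be^{i\vartheta}|^{p-5}\sin^4\vartheta\,d\vartheta .
\end{equation}
As $p\ne3$, this has a fixed nonzero sign. Hence there is a bounded, compactly supported real function $\varrho$, depending only on $p,\mu,\zeta$, with $\int\varrho\ne0$ and
\[
\int Z_+\,dt=\frac{\lambda^{(3-p)/2}}N\Big[\psi(y_0)\varrho\Big(\frac{x-x_0}\lambda\Big)+O(M\theta\lambda^{\nu/2})1_{|x-x_0|\lesssim\lambda}\Big].
\]
The same formula holds for $Z_-$ without the main term.

Now average $\Delta$ over the phases and integrate over $|x_0|\le1/\lambda$, with the real weight
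\[
2\Re\Big(e^{-i\Phi}\,\frac{i\theta\lambda^{(p-5)/2}\phi(x_0)}{\psi(y_0)\int\varrho}\Big).
\]
The result is $N^{-1}\theta\,Q(\phi+e)$. Young's inequality and $\|\phi\|_\Sigma\le M$ give $\|e\|\le M\lambda^{\nu/2}$, with $M$ independent of $C_0$. Also $\|(1-Q)\phi\|\le MN_k^{-1/10}$. For $C_0$ large, $\|\Lambda Q(\phi+e)\|\ge G/2$. The weight has total mass at most $M\lambda^{-2}$. So some choice of $x_0$ and of the phases satisfies the conclusion.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Fix $f\in C_0^\infty(\R)$ before choosing $N_1$. We shall find $u_0$ with $\|u_0-f\|_{H^s}=o(1)$ as $N_1\to\infty$, which gives density. Let $U_k,\gamma_k,\Lambda_k,\phi_k$ be given by Proposition \ref{ampl} with $N=N_k$, and set
\[
\theta_k=N_k^{-\sigma/2},\qquad\rho_k=N_k^{-\nu\sigma/4},\qquad\tau_k=N_k^{-5/6}.
\]
We first build a chain of finite length $n$. While working on level $k$ we write $N=N_{k+1}$.

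\subsection{Choice of the data}

By downward induction on $k\le n$ we choose times $T_k$ and signals $\psi_k$ with
\begin{equation}\label{signal}
\frac4{\gamma_k}\le T_k\le\frac{2\log N_k}{\gamma_k},\qquad\|\psi_k\|=\theta_k,\qquad\|\psi_k\|_\Sigma\le M\theta_k .
\end{equation}
Level $k$ will hit level $k-1$ at time $t_k=T_k+\tau_k$. Put $t_{n+1}=0$. Note that \eqref{signal} on level $k+1$ gives $t_{k+1}=o(1/\gamma_k)$.

Define $T_k^*$ and $G_k$ by
\[
G_k=e^{\gamma_kT_k^*}=N^{1+C_1\eps}\theta_k/\theta_{k+1}\le N_k^2 .
\]
For $k=n$, put $\Delta_n=N^{-1}\theta_{n+1}\phi_n$. For $k<n$, apply Lemma \ref{couple} with
\begin{gather*}
U=U_k(t_{k+1}),\qquad U'=U_{k+1}(T_{k+1}),\qquad\psi=\psi_{k+1},\\
\Lambda=\Lambda_k(T_k^*,t_{k+1}),\qquad\phi=\Lambda_k(t_{k+1},0)\phi_k,\qquad G=G_k .
\end{gather*}
Its hypotheses follow from Proposition \ref{ampl} and \eqref{reg1}. We obtain a phase $\varphi_4$, pumps $\pi_1,\pi_3$, a kick $K_k$ and a difference $\Delta_k$. If $C_1$ is large, then in all cases
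\[
\|\Lambda_k(T_k^*,t_{k+1})\Delta_k\|\ge\theta_k,\qquad\|\Delta_k\|\le M\theta_{k+1}/N .
\]
Let $T_k\le T_k^*$ be the first time after $t_{k+1}$ at which $\|\Lambda_k(T_k,t_{k+1})\Delta_k\|=\theta_k$, and put
\[
\psi_k=\Lambda_k(T_k,t_{k+1})\Delta_k .
\]
Then \eqref{signal} follows from \eqref{upper} and \eqref{reg1}. The constant in \eqref{signal} comes from Lemma \ref{reg} alone. So the exponents in $M$ do not grow during the induction.

Next we choose frames. Level $1$ consists of two packets. One has profile $f$ and a frame $\Gamma_f$ with frequency $2N_1$ and initial center $0$. The other is an amplifier, whose frame $\Gamma_1$ has frequency $N_1$ and initial center $-N_1$. Given $\Gamma_k$ with $k<n$, let
\[
\Gamma^jw=e^{i(jNx-j^2N^2(t-t_{k+1}))}w\big(t,x-2jN(t-t_{k+1})\big).
\]
Level $k+1$ consists of an amplifier with frame $\Gamma_{k+1}=e^{i\varphi_4}\Gamma_k\Gamma^4$, and two pumps with frames $\Gamma_k\Gamma^1$ and $\Gamma_k\Gamma^3$. The subscript $k$ on $v,x,P,Q$ will refer to the amplifier of level $k$.

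Let $a\in[0,1]$. The profiles of the amplifiers are
\[
U_k(0)-\Lambda_k(0,t_{k+1})K_k(U')\quad(k<n),\qquad U_n(0)+a\Delta_n ,
\]
and those of the pumps of level $k+1$ are $S(-t_{k+1})\pi_j$. Each profile other than $f$ is then multiplied by $\chi(2x/N_\alpha^{1/2})$. In $L^2$ this changes an amplifier profile by $O(N_k^{-5/4})$ and a pump profile by $O(MN^{-1/2})$.

Conditions \eqref{hyp} hold. Let $u^{n,a}$ be the solution with this datum, decomposed as in Proposition \ref{decouple}.

We record the geometry. By induction on $k$, amplifier $k$ lies to the left of the origin and of all other centers of level at most $k$ until time $t_k$. Its distance from each of them is at least $2N_k(t_k-t)$. This is at least $2N_k^{1/6}$ for $t\le T_k$, and at least $N_k/M$ for $t\le2t_{k+1}$. Its distance from the centers of level $k+1$ is at least $2N|t-t_{k+1}|$.

\subsection{Transmission of the signal}

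\begin{lemma}\label{transmit}
Let $a\in\{0,1\}$ and $w_k=\Gamma_k^{-1}v_k-U_k$. For all $k\le n$,
\[
\|w_k(T_k)-a\psi_k\|_\Sigma\le\theta_k\rho_k .
\]
\end{lemma}

\begin{proof}
We use downward induction. With $e_k=\Gamma_k^{-1}Q_kE$, we have
\begin{equation}\label{weq}
\LL w_k=F'(U_k)w_k+\mathcal R(w_k)+e_k+O_{L^1\Sigma}(N_k^{-10}).
\end{equation}
For $k<n$, let $I=[t_{k+1}-\tau_{k+1},t_*]$, where $t_*=t_{k+1}+\tau_{k+1}$. For $k=n$, let $I$ be empty and $t_*=0$.

\emph{Step 1: outside the collision.} We claim that
\begin{equation}\label{noise}
\|e_k\|_{L^1([0,T_k]\setminus I;L^2)}\le MN^{-1-\sigma}.
\end{equation}
By Proposition \ref{decouple}(iv), replacing $E$ by $E^{k+1}$ costs $N_{k+2}^{-1+\delta}\le N^{-1-\sigma}$. By \eqref{local}, we may restrict to $|x-x_k|\le N_k^{1/8}$. Now
\[
|E^{k+1}|\le M\sum_w\big(|v_k|^{p-1}|w|+|w|^p\big),
\]
where $w$ runs over $r$ and the other packets of level at most $k+1$. By the geometry, our region lies in each corresponding set $\Omega$, and $d(0)\ge N/M$ or $N_k/M$ according to the level. So (v) applies and gives the bound $MN_k^{-1-c}$. This proves \eqref{noise}, since $\sigma\ll c$.

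\emph{Step 2: the collision.} Let $k<n$, and put $v=U'+w_{k+1}(T_{k+1})$. By (ii), each packet of level $k$ or $k+1$, viewed in its own frame, changes by at most $M\tau_{k+1}^{1/2}+N_k^{-4/5}\le N^{-2/5}$ in $L^2$ during $I$.

By (ii) and $L^2$ stability, the pumps at time $t_{k+1}$ are within $MN^{-1/2}$ of $\pi_1,\pi_3$. By (ii), \eqref{weq} and Lemma \ref{reg}, a continuity argument gives
\begin{equation}\label{early}
\|w_k(t)\|\le MN_k^{-1+\delta},\qquad\|w_k(t)\|_\Sigma\le MN_k^{-4/5}\qquad(0\le t\le t_*).
\end{equation}

Thus on $I$, in the frame $\Gamma_k$ and with time measured from $t_{k+1}$, the four colliding packets are within $N^{-1/3}$ in $L^2$ of
\[
U,\qquad\pi_1^{(1)},\qquad\pi_3^{(3)},\qquad e^{i\varphi_4}v^{(4)}.
\]
The remainder $r$ and the other packets of level at most $k$ are centered at distance at least $N_k/M$. By (ii) and (iii), their $L^2$ norms on $|x-x_k|\le N_k^{1/8}$ are at most $N^{-1/3}$. All these functions are bounded pointwise by $M$. Since $\tau_{k+1}N^{-1/3}=N^{-7/6}$, (iv) and \eqref{local} give
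\[
-i\int_Ie_k\,dt=K_k(v)+O_{L^2}(MN^{-1-\sigma}).
\]

For $t\in I$ we have $\|\Lambda_k(t_{k+1},t)g-g\|\le M\tau_{k+1}^{1/2}\|g\|_{H^1}$. By (ii), inserting this propagator in the integral costs $MN^{-5/12}N_k^{-4/5}\le N^{-1-\sigma}$. By \eqref{early} and \eqref{reg2}, the contribution of $\mathcal R(w_k)$ on $[0,t_*]$ is also at most $N^{-1-\sigma}$. Duhamel's formula, \eqref{noise} and our choice of profile now give
\[
w_k(t_*)=\Lambda_k(t_*,t_{k+1})\big(K_k(v)-K_k(U')\big)+O_{L^2}(MN^{-1-\sigma}).
\]
By the inductive hypothesis and Lemma \ref{kick},
\[
K_k(v)-K_k(U')=a\Delta_k+O_{L^2}(MN^{-1}\theta_{k+1}\rho_{k+1}).
\]
So $z=w_k-a\Lambda_k(t,t_{k+1})\Delta_k$ satisfies
\begin{equation}\label{z}
\|z(t_*)\|\le\frac MN\big(\theta_{k+1}\rho_{k+1}+N^{-\sigma}\big),\qquad\|z(t_*)\|_\Sigma\le MN_k^{-4/5}.
\end{equation}
For $k=n$, \eqref{z} is immediate from the choice of the data.

\emph{Step 3: amplification.} Put $\Xi(t)=\theta_ke^{\gamma_kt}/G_k$, so that $\Xi\le\theta_k$ on $[t_*,T_k]$. On this interval $\Lambda_k(t,t_{k+1})\Delta_k$ has $L^2$ norm at most $M\Xi(t)$ and $\Sigma$ norm at most $M\theta_k$.

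Suppose that $\|z\|\le\Xi$ and $\|z\|_\Sigma\le\theta_k$ on an initial subinterval. There \eqref{reg2} gives
\[
\|\mathcal R(w_k)\|\le M\theta_k^\nu\,\Xi,\qquad\|\mathcal R(w_k)\|_\Sigma\le M\theta_k^{1+\nu}.
\]
From \eqref{upper}, \eqref{noise}, \eqref{z} and the definition of $G_k$, we get
\[
\|z(t)\|\le M\,\Xi(t)\big(\rho_{k+1}+N^{-\sigma/2}+\theta_k^\nu\big)\le M\rho_k^{1+2\sigma}\,\Xi(t).
\]
Then \eqref{reg1} and (ii) give
\[
\|z(t)\|_\Sigma\le M\rho_k^{1+2\sigma}\theta_k+MN_k^{-4/5}.
\]
Since $\eps\ll\nu\sigma^2$, this is at most $\theta_k\rho_k$. Both assumptions have been improved, so they hold up to $T_k$. The lemma follows.
\end{proof}

By (ii) and (iii), the other packets and $r$ contribute $O(N_k^{-1+\delta})$ to $P_ku^{n,a}$. By \eqref{signal}, $P_k$ fixes $\Gamma_k\psi_k$ up to an error $o(\theta_k)$. Hence
\begin{equation}\label{apart}
\big\|P_k(u^{n,1}-u^{n,0})(T_k)\big\|\ge\theta_k/2\qquad\text{for all }k\le n .
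\end{equation}

\subsection{Passage to the limit}

Now let $n\to\infty$. The frequencies $\xi_\alpha$, and hence the operators $P_k$, do not depend on $n$. The centers, phases and times $T_k$ do, but on each level they range over a compact set. We claim that the family $\{u^{n,a}\}$ is precompact in the space \eqref{space}.

Each $E^k$ is bounded in $L^\infty_tL^2_x$ uniformly in $n$ and $a$. So by (iv), the functions $t\mapsto\|E(t)\|$ are uniformly integrable. With (ii), (iii) and the Arzel\`a--Ascoli theorem, it follows that $r$ and each fixed $v_\alpha$ range over precompact subsets of $C([0,1];L^2)$. They are also bounded in $L^\infty$, so they range over precompact subsets of $L^p_{\rm loc}$.

It remains to sum over $\alpha$. For every packet other than $f$ we have $|\xi_\alpha-2N_1|\ge N_\alpha/2$. Therefore
\begin{equation}\label{Hs}
\|\Gamma_f^{-1}v_\alpha\|_{L^\infty H^s}\le M_\alpha N_\alpha^{\max(s,-1)}.
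\end{equation}
For fixed $L$, the bound $|v_\alpha|\le M_\alpha\la x-x_\alpha\ra^{-1/2}$ gives
\[
\int_0^1\!\int_{-L}^L|v_\alpha|^p\,dx\,dt\lesssim_LM_\alpha N_\alpha^{-1/2}.
\]
Both bounds decay like a power of $N_\alpha$, since $\eps$ is small depending on $s$. This proves the claim.

Apply the symmetry $\Gamma_f^{-1}$ to all the solutions, and conjugate the $P_k$ accordingly. Pass to a subsequence along which $u^{n,0}$, $u^{n,1}$ and every $T_k$ converge, and call the limiting solutions $u^0,u^1$. Convergence in $L^p_{\rm loc}$ shows that they solve \eqref{nls} in distributions.

For all $a$, the data of $u^{n,a}$ and $u^{n,0}$ differ by at most $\|\Delta_n\|\to0$ in $L^2$. So they have a common limit $u_0$. By \eqref{Hs}, $\|u_0-f\|_{H^s}=o(1)$.

Since $P_k$ is bounded from $H^s$ to $L^2$, inequality \eqref{apart} passes to the limit for every $k$. The limiting times are positive and tend to $0$. As $u^0,u^1$ are continuous in time, they differ on $(0,T)\times\R$ for every $T>0$.

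The function $a\mapsto\|P_1(u^{n,a}-u^{n,0})(T_1)\|$ is continuous. By \eqref{apart} it takes any prescribed value in $[0,\theta_1/2]$ at some $a=a_n$. A limit point of $u^{n,a_n}$ is a solution with datum $u_0$, and different prescribed values give different solutions.

Finally, the flow is continuous from $L^2$ to $C([0,1];L^2)\cap L^4_tL^\infty_x$, which embeds in the space \eqref{space}. So we may replace each of our data by a sufficiently close Schwartz function. This completes the proof of Theorem \ref{main}. \qed

\subsection{Remarks}

\begin{remark}
For $p=3$ and $\mu=-1$, Propositions \ref{ampl} and \ref{decouple} and their proofs remain valid. So the focusing cubic equation has amplifiers. What it lacks is a way to connect them, since the coefficient \eqref{jacobi} vanishes. This is consistent with Theorem \ref{hkv}.
\end{remark}

\begin{remark}
The solutions constructed here stay bounded in $H^s$, and the discontinuity occurs at data with infinitely many active frequency scales. Theorem \ref{main} makes no assertion about continuity at smooth data, or about a priori $H^s$ bounds for general solutions.
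\end{remark}

\begin{remark}
We expect the same result for all mass-subcritical powers in higher dimensions. Our proof does not cover them, since Section \ref{dec} relies on the embedding $H^1(\R)\subset L^\infty(\R)$.
\end{remark}

\end{document}
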